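\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\iso}{\cong}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\MF}{\cat{MF}}
\newcommand{\MFdg}{\mathrm{MF}^{\mathrm{dg}}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Singularity categories in the quasi-homogeneous case]{Enhancements of singularity categories in the quasi-homogeneous case}
\author{Claude}
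\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two quasi-homogeneous isolated hypersurface singularities with equivalent triangulated singularity categories are isomorphic, up to Kn\"orrer periodicity. The equivalence is not assumed to have a dg lift. We deduce this from a description of the enhancements: each $\ZZ/2$-graded dg enhancement of the singularity category of a semi-quasi-homogeneous singularity comes from a singularity with the same principal part.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the triangulated categories of algebraic geometry is to decide how much they remember without a dg enhancement. For derived categories the answer is very satisfactory. Orlov \cite{Or} showed that equivalences between derived categories of smooth projective varieties are of Fourier--Mukai type. Lunts and Orlov \cite{LO} related this to the uniqueness of enhancements, and Canonaco and Stellari \cite{CS} extended both results to perfect complexes with support conditions. Uniqueness is now known for the derived categories of all abelian categories \cite{CNS}; see \cite{CNS2} for a recent survey.

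These arguments rest on the vanishing of negative extensions between suitable generators. They say nothing about categories of matrix factorizations, which are $2$-periodic. Let $f\in\CC[[x_1,\dots,x_n]]$ define an isolated singularity. We write $\MFdg(f)$ for the $\ZZ/2$-graded dg category of matrix factorizations of $f$. Its homotopy category $\MF(f)$ is the singularity category of the hypersurface $f=0$. We call two singularities \emph{Kn\"orrer equivalent} if, after a formal change of coordinates, one is obtained from the other by adding the squares of an even number of new variables. Such singularities have equivalent categories \cite{Kn}.

The converse holds for dg categories, by work of Hua and Keller \cite{HK} and Kalck \cite{Ka}. For triangulated categories it is classical for simple singularities (see \cite{Yo}). It also holds for isolated compound Du Val singularities with a crepant resolution, by the solution of the Donovan--Wemyss conjecture \cite{JKM}. In these cases one has finitely many indecomposable objects or a cluster tilting object, and this forces the enhancement to be unique \cite{Mu,JKM}. The periodic tilting theorem of \cite{SaS} needs a bound on the global dimension. In general periodic categories can have several enhancements \cite{RV}, and so can categories with a bounded $t$-structure \cite{RSV}.

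\medskip

Our first main result settles the question for quasi-homogeneous singularities, in all dimensions and for all weights.

\begin{thm}\label{thm:main1}
Let $f$ and $g$ be quasi-homogeneous isolated singularities over $\CC$. There exists a $\CC$-linear exact equivalence $\MF(f)\iso\MF(g)$ if and only if $f$ and $g$ are Kn\"orrer equivalent.
\end{thm}

For the second one, consider a polynomial $f_0\in\CC[x_1,\dots,x_n]$ such that
\begin{itemize}
\item[$(\ast)$] \emph{$n\ge2$, and $f_0$ has an isolated singularity and is homogeneous of degree $d$ for positive integer weights $w_1,\dots,w_n$ with $2w_i<d$.}
\end{itemize}
Every quasi-homogeneous isolated singularity which is not of type $A$ is, in suitable coordinates, the sum of such an $f_0$ and of a nondegenerate quadratic form in other variables. A series $f$ has \emph{principal part} $f_0$ if all the monomials of $f-f_0$ have weighted degree greater than $d$.

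\begin{thm}\label{thm:main2}
Let $f$ have principal part $f_0$ satisfying $(\ast)$, and let $q$ be a nondegenerate quadratic form in a (possibly empty) set of new variables.

{\rm(i)} Every $\ZZ/2$-graded dg enhancement of $\MF(f+q)$ is quasi-equivalent to $\MFdg(f'+q)$, for some $f'$ with principal part $f_0$.

{\rm(ii)} If $g$ is any isolated hypersurface singularity with $\MF(g)\iso\MF(f+q)$, then $g$ is Kn\"orrer equivalent to $f'+q$, for some $f'$ with principal part $f_0$.
\end{thm}

Thus the triangulated category knows that the singularity is semi-quasi-homogeneous, and it determines the weights, the Milnor number and the moduli of $f_0$. We do not determine which $f'$ occur, and we do not claim that a given equivalence has a dg lift.

\medskip

\noindent{\bf Motivations.} The category $\MF(f)$ is the category of B-branes of a Landau--Ginzburg model, and Theorem \ref{thm:main1} recovers a quasi-homogeneous potential from it. Already for equal weights this is a Torelli theorem. Indeed, comparing tangent cones, we get the following.

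\begin{cor}
Two smooth complex projective hypersurfaces of degree at least $3$ are projectively equivalent if and only if their completed affine cones have equivalent triangulated singularity categories.
\end{cor}

Theorem \ref{thm:main2} also bounds the possible failure of uniqueness of enhancements, a question left open for matrix factorizations in \cite{CNS}. Fix a monomial basis of the Jacobian algebra $\Jac(f_0)$, and let $\mu_1,\dots,\mu_s$ be its elements of degree greater than $d$. By Arnold's normal form \cite[\S12]{AGV}, any $f'$ with principal part $f_0$ becomes $f_0+\sum a_j\mu_j$ after a change of coordinates. The socle of $\Jac(f_0)$ has degree $\sum(d-2w_i)$. This gives the next statement.

\begin{cor}
Every $\ZZ/2$-graded dg enhancement of $\MF(f_0+q)$ occurs in the family $\MFdg(f_0+\sum a_j\mu_j+q)$, with $a\in\CC^s$. If $\sum(d-2w_i)\le d$, and so in particular for the simple elliptic hypersurface singularities, the $\ZZ/2$-graded enhancement is unique.
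\end{cor}

\noindent{\bf The plan of the paper.} As in \cite{CS}, we probe the category with the structure sheaves of infinitesimal neighbourhoods. Here these are the \emph{weighted} neighbourhoods of the singular point. In Section \ref{sec:prel} we encode an enhancement as an $A_\infty$-structure on an exterior algebra, following \cite{Dy,Ef,Se}. In Section \ref{sec:pres} we write the neighbourhoods as twisted complexes over this unknown structure, and we determine their leading terms. This needs a bound on the weights of the higher products, which at first is available only for equal weights. Section \ref{sec:weights} propagates the bound along a path of weight systems ending at $(w_1,\dots,w_n)$. In Section \ref{sec:proofs} we construct the potential $f'$ and conclude by means of the mirror functor of Cho, Hong and Lau \cite{CHL}.

\medskip

\noindent{\bf Notation.} Categories and functors are $\CC$-linear. We set $S:=\CC[[x_1,\dots,x_n]]$, with maximal ideal $\mm$. An \emph{enhancement} of a triangulated category $\cat{T}$ is a $\ZZ/2$-graded pretriangulated dg category $\cat{B}$ with an exact equivalence $H^0(\cat{B})\iso\cat{T}$. We require no compatibility with the periodicity isomorphisms. All $A_\infty$-algebras and their morphisms are $\ZZ/2$-graded and strictly unital; see \cite{Se2} for these and for twisted complexes. Signs are chosen so that the Maurer--Cartan equation reads $\sum_k m_k(\delta,\dots,\delta)=0$. Until Section \ref{subsec:end} we fix $f$, $f_0$ and $q$ as in Theorem \ref{thm:main2}. Notice that $f\in\mm^3$.

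\section{Preliminaries}\label{sec:prel}

We first recall what we need about matrix factorizations. Then we attach to an enhancement an $A_\infty$-algebra and introduce weights on its operations.

\subsection{Matrix factorizations}\label{subsec:mf}

The following facts hold for every isolated singularity $g\in\CC[[y_1,\dots,y_r]]$, with $R:=\CC[[y]]/(g)$.
\begin{itemize}
\item[(F1)] $\MF(g)$ is equivalent to the quotient of $\mathrm{D}^b(\mathrm{mod}\,R)$ by the perfect complexes. It is idempotent complete and has Serre functor $[r]$ (see \cite{Bu,Yo}).
\item[(F2)] $\MFdg(g)$ and $\MFdg(g+z_1^2+z_2^2)$ are quasi-equivalent \cite{Kn,Dy}.
\item[(F3)] Every nonzero object classically generates $\MF(g)$ \cite{Ta}.
\end{itemize}
By (F2) we may assume that $q=0$ or $q=z^2$. We set $\cat{T}:=\MF(f+q)$.

To treat the two cases together, put $Q:=\CC$ in the first one and $Q:=\CC[c]/(c^2-1)$, with $c$ odd, in the second one. In the second case $Q$ is a quasi-isomorphic subalgebra of the dg endomorphism algebra of the factorization $z\cdot z$. Tensoring with this factorization is a dg functor $\MFdg(f)\to\MFdg(f+z^2)$. Up to quasi-isomorphism, it tensors the morphism complexes with $Q$.

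In both cases a finitely generated $S/(f)$-module $M$ defines an object of $\cat{T}$, again denoted by $M$, and short exact sequences give distinguished triangles. If $q=z^2$, then $c$ gives an isomorphism $M\to M[1]$ which is natural in $M$.

Let $K\in\cat{T}$ be the object defined by $S/\mm$. Let $\Lambda$ be the exterior algebra on odd generators $\theta_1,\dots,\theta_n$. Write $f=\sum x_if_i$, where each monomial of $x_if_i$ occurs in $f$, and set
\[
\tau:=\sum x_i\theta_i\in S\otimes\Lambda,\qquad
\partial:=\tau\cdot(-)+\sum f_i\frac{\partial}{\partial\theta_i}.
\]
Then $\partial^2=f$ on $S\otimes\Lambda$. The Koszul factorization of the residue field \cite{Dy} gives an isomorphism
\begin{equation}\label{eqn:koszul}
\Hom^*_{\cat{T}}(K,M)\iso H^*(M\otimes\Lambda,\partial)\otimes Q,
\end{equation}
natural in $M$ and compatible with long exact sequences. In particular $\End^*_{\cat{T}}(K)=\Lambda\otimes Q$. Here the $\theta_i$ are, up to sign, the components of the connecting morphism of
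\begin{equation}\label{eqn:first}
0\to\mm/\mm^2\to S/\mm^2\to S/\mm\to0.
\end{equation}
They generate the radical of $\Lambda\otimes Q$. The \emph{scalar part} of an element of $\Lambda\otimes Q$, or of a matrix of such elements, is its reduction modulo the radical.

\subsection{Models}

From now on we fix an enhancement $\cat{B}$ of $\cat{T}$. Let $A=(\Lambda,m_2,m_3,\dots)$ be a minimal $A_\infty$-structure extending the exterior product. Then $A\otimes Q$ is an $A_\infty$-algebra, and
\begin{equation}\label{eqn:unit}
m_k(\dots,a,\dots)=0\qquad\text{for }k\ge3\text{ and }a\in1\otimes Q.
\end{equation}
A \emph{model} is such an $A$, together with a quasi-isomorphism from $A\otimes Q$ to the dg endomorphism algebra of $K$ in $\cat{B}$. Given a model, twisted complexes over $A\otimes Q$ are objects of $\cat{T}$. By (F1) and (F3), $\cat{B}$ is quasi-equivalent to the dg category of perfect $A\otimes Q$-modules.

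A model can be changed as follows. Let $\Psi_1$ be an automorphism of the superalgebra $\Lambda$, and let $\Psi_r$, for $r\ge2$, be normalized Hochschild cochains of arity $r$ and parity $r-1$. Then $\Psi=(\Psi_r)$ is an $A_\infty$-isomorphism $A'\to A$ for a unique structure $A'$. Suppose that $\Psi_1=\id$ and that the only other component is $\phi=\Psi_{k-1}$. Then the $m_j$ with $j<k$ are unchanged, and $m_k$ changes by the coboundary of $\pm\phi$. We call this the \emph{change of model by $\phi$}.

\begin{lem}
There exists a model.
\end{lem}

\begin{proof}
The $\ZZ$-graded algebra $E:=\bigoplus_i\Hom_{\cat{T}}(K,K[i])$ has two central units $u$ and $u'$ of degree $2$, given by the periodicity of $\MFdg(f+q)$ and of $\cat{B}$. As $E^0$ is finite dimensional, $u'u^{-1}$ has a central square root $\lambda$. Multiplication by $\lambda^i$ on $E^i$ is an automorphism of $E$ sending $u$ to $u'$. Hence the cohomology $E/(u'-1)$ of the dg endomorphism algebra of $K$ in $\cat{B}$ is isomorphic to $E/(u-1)=\Lambda\otimes Q$. Take a minimal $A_\infty$-structure on it.

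The superalgebra $Q$ is central simple. So $\phi\mapsto\phi\otimes Q$ is a quasi-isomorphism between the Hochschild complexes of $\Lambda$ and $\Lambda\otimes Q$, compatible with brackets. Suppose that $m_3,\dots,m_{k-1}$ come from $\Lambda$. By injectivity on cohomology, the $A_\infty$-equation for $m_k$ has a solution coming from $\Lambda$. By surjectivity, we can choose this solution to differ from $m_k$ by a coboundary, which we then remove. Induction on $k$ gives the claim.
\end{proof}

We will use the Hochschild--Kostant--Rosenberg theorem in the following form (see \cite[Sect.\ 3]{Se}). The map
\begin{equation}\label{eqn:hkr}
\phi\longmapsto\phi(\tau,\dots,\tau)\in\CC[x]_k\otimes\Lambda
\end{equation}
on cochains of arity $k$ kills coboundaries and identifies $\mathrm{HH}^k(\Lambda,\Lambda)$ with $\CC[x]_k\otimes\Lambda$. Here $\CC[x]_k$ denotes the forms of ordinary degree $k$.

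\subsection{Weights}

A \emph{weight system} is a tuple of real numbers $\omega=(e_1,\dots,e_n;\sigma)$, with $0<e_i<\sigma$, such that every monomial of $f$ has weight at least $2\sigma$ when we set
\[
\wt(x_i):=e_i,\qquad\wt(\theta_i):=\sigma-e_i,\qquad\wt(c):=0.
\]
So $\tau$ has weight $\sigma$, and the radical of $\Lambda\otimes Q$ is its part of positive weight. We say that an element \emph{has weight $\ge a$} (or $>a$) if all its homogeneous components do.

A cochain $\phi$ is homogeneous of weight $a$ if
\[
\wt\,\phi(a_1,\dots,a_k)=a+\sum_j(\wt(a_j)-\sigma).
\]
With this convention \eqref{eqn:hkr} preserves weights, the identity has weight $\sigma$ and $m_2$ has weight $2\sigma$.

\begin{definition}
Let $N\le\infty$. A model is \emph{admissible up to $N$} if $m_k$ has weight $\ge2\sigma$ for $3\le k\le N$. It is \emph{strictly admissible up to $N$} if these $m_k$ have weight $>2\sigma$. We denote by $\bar m_k$ the component of weight $2\sigma$ of $m_k$.
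\end{definition}

Both properties are preserved by a change of model all of whose components are homogeneous of weight $\sigma$. We call such a change \emph{homogeneous}.

\begin{lem}\label{lem:high}
Let $k\ge3$ satisfy $k\min_ie_i>2\sigma$. A model which is (strictly) admissible up to $k-1$ becomes (strictly) admissible up to $k$ after the change by a cochain of arity $k-1$.
\end{lem}

\begin{proof}
The coboundary of $m_k$ is quadratic in $m_3,\dots,m_{k-1}$. So the part of $m_k$ of weight $<2\sigma$ (respectively $\le2\sigma$) is a cocycle. It is a coboundary by \eqref{eqn:hkr}, because $\CC[x]_k\otimes\Lambda$ has weight $>2\sigma$.
\end{proof}

\section{Presenting infinitesimal neighbourhoods}\label{sec:pres}

In this section we fix a model and a weight system. A general commutative diagram in $\cat{T}$ cannot be expected to lift to $\cat{B}$, and even octahedra are not unique (see \cite{CO}). So we only lift one tower, or one morphism of towers, at a time.

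\subsection{Presentations}

For a real number $b$, let $I_{\ge b}$ (respectively $I_{>b}$) be the ideal of $S$ generated by $f$ and by the monomials of weight $\ge b$ (respectively $>b$). Set
\[
M_b:=S/I_{>b},\qquad M_{<b}:=S/I_{\ge b},\qquad C_b:=I_{\ge b}/I_{>b}.
\]
The nonzero $C_b$ are the \emph{layers}. They are killed by $\mm$, so there are distinguished triangles
\begin{equation}\label{eqn:tower}
C_b\otimes K\xrightarrow{\ \iota\ }M_b\longrightarrow M_{<b}\longrightarrow C_b\otimes K[1].
\end{equation}
Moreover $C:=\bigoplus_bC_b=\CC[x]/(\ini(f))$, where $\ini(f)$ is the part of lowest weight of $f$. We write $C_{\le B}$ for the quotient algebra $\bigoplus_{b\le B}C_b$.

An element of $\Hom(C_a,C_b)\otimes\Lambda\otimes Q$ has \emph{gap} $b-a$. Its weight is the sum of its gap and of its weight in $\Lambda\otimes Q$. We consider twisted complexes $P=(C_{\le B}\otimes K,\delta)$ in which all the components of $\delta$ have positive gap. Such a $P$ has quotients $P_b$ and $P_{<b}$, which sit in triangles like \eqref{eqn:tower}.

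\begin{definition}
A \emph{presentation of height $B$} is such a twisted complex $P$, together with isomorphisms $\varphi_b\colon M_b\to P_b$ in $\cat{T}$, for $b\le B$, commuting with the projections.
\end{definition}

By (TR3) there are then automorphisms $\psi_b$ of $C_b\otimes K$ with $\varphi_b\iota=\iota\psi_b$. The presentation is \emph{normalized} if the $\psi_b$ can be chosen with scalar part the identity. Any presentation becomes normalized after conjugating $\delta$ by the scalar parts of the $\psi_b$.

Normalized presentations exist and can be extended to any greater height. To add the layer $C_b$, represent the last morphism of \eqref{eqn:tower} by a cocycle on $P_{<b}$ and apply (TR3). Moreover, an $A_\infty$-isomorphism $\Psi$ transports normalized presentations from one model to the other, by the rule $\delta\mapsto\sum_r\Psi_r(\delta,\dots,\delta)$.

The next lemma controls the ambiguity in (TR3). It is the only place where we use that $n\ge2$.

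\begin{lem}\label{lem:scalar}
Let $J$ be an ideal with $I_{>b}\subseteq J\subseteq I_{\ge b}$, and put $L:=I_{\ge b}/J$. If $\Delta\in\Hom^*_{\cat{T}}(K,L\otimes K)$ is killed by the inclusion $L\otimes K\to S/J$, then the scalar part of $\Delta$ is zero.
\end{lem}

\begin{proof}
By \eqref{eqn:koszul} we can ignore $Q$, and $\Delta\in L\otimes\Lambda$ is a boundary in $(S/J)\otimes\Lambda$. So there is $h\in S\otimes\Lambda$ such that $\partial h=g+fg'$ lifts $\Delta$, where the coefficients of $g$ in $S$ have weight $\ge b$. Replacing $h$ by $h-\partial g'$, we may assume that $\partial h=g$.

The component of weight $b$ of $g$ has the form $s\otimes1$, and $s$ represents the scalar part of $\Delta$. The operator $\partial$ raises weights by at least $\sigma$. Hence
\[
fh=\partial g=s\tau+(\text{terms of weight}>b+\sigma).
\]
If $s\ne0$, it follows that $\ini(f)$ divides both $x_1s$ and $x_2s$, and therefore divides $s$. So $s\in I_{>b}$.
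\end{proof}

\subsection{Lifting morphisms of towers}

Let $y$ be one of $1,x_1,\dots,x_n$ or, if $q=z^2$, the element $c$. Put $e:=\wt(y)$. Then $y$ gives morphisms $y_b\colon M_{b-e}\to M_b$, odd if $y=c$, which commute with the projections. The induced morphisms on the layers have a scalar part $\bar y\in\End(C)\otimes Q$. This is the multiplication by $y$, up to a nonzero constant if $y=c$.

\begin{lem}\label{lem:lift}
Let $P$ and $P'$ be normalized presentations of height $B$. There is a closed morphism $Y\colon P\to P'$ all of whose components have gap $\ge e$, and such that $Y-\bar y$ has weight $>e$.
\end{lem}

\begin{proof}
We construct cocycles $Y_b\colon P_{b-e}\to P'_b$ of gap $\ge e$ which represent $y_b$. We use induction over the finitely many $b\le B$ at which the source or the target changes. Let $Y_-\colon P_{<b-e}\to P'_{<b}$ be the previous cocycle, and let $\pi$ and $\pi'$ be the projections. For any cocycle $Y_b$ representing $y_b$, the cocycles $\pi'Y_b$ and $Y_-\pi$ are cohomologous. Composition with $\pi'$ is a surjective map of complexes. So we can add a boundary to $Y_b$ and get $\pi'Y_b=Y_-\pi$. Then $Y_b$ has gap $\ge e$.

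Let $G\colon C_{b-e}\otimes K\to C_b\otimes K$ be the new component of gap $e$. We have $\iota G=Y_b\iota$. So the difference between $(\psi'_b)^{-1}G\psi_{b-e}$ and the morphism induced by $y$ is killed by $\iota\colon C_b\otimes K\to M_b$. By Lemma \ref{lem:scalar}, the scalar part of $G$ is $\bar y$. Take for $Y$ the composition of $P\to P_{B-e}$ with $Y_B$.
\end{proof}

The \emph{first column} of $\delta$ is $\delta(1)\in C_{\le B}\otimes\Lambda\otimes Q$. It determines the leading term of $\delta$.

\begin{prop}\label{prop:leading}
Assume that the model is admissible up to the number of layers of $C_{\le B}$. Let $(P,\delta)$ be a normalized presentation of height $B$ whose first column has weight $\ge\sigma$, with component $p$ in weight $\sigma$.

{\rm(i)} We have $p\in C_{\le B}\otimes\Lambda$, and $\delta$ is the multiplication by $p$ up to terms of weight $>\sigma$.

{\rm(ii)} The same holds, with the same $p$, for every normalized presentation $(P',\delta')$ of height $B$.
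\end{prop}

\begin{proof}
Denote by $\delta_b$ and $\delta'_b$ the components of gap $b$. Fix $b>0$ and suppose that the components of smaller gap have weight $\ge\sigma$. Suppose also that $\delta_b$ and $\delta'_b$ have weight $\ge a$, for some $a\le\sigma$, and let $\epsilon$ and $\epsilon'$ be their components of weight $a$. For $Y$ as in Lemma \ref{lem:lift} we have
\[
\sum_k m_k(\delta',\dots,\delta',Y,\delta,\dots,\delta)=0.
\]
Consider the terms of gap $b+e$.

A term containing $\delta_b$ or $\delta'_b$ has $k=2$ and contains the component of gap $e$ of $Y$. The remaining terms contain only components of $\delta$ and $\delta'$ of gap less than $b$. In these we may replace $Y$ by $Y-\bar y$: for $k=2$ this is because of the gap, and for $k\ge3$ it follows from \eqref{eqn:unit}. By admissibility they have weight $>\sigma+e$. So the part of weight $a+e$ of the equation says that
\begin{equation}\label{eqn:commute}
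\epsilon'\,\bar y=(-1)^{|y|}\,\bar y\,\epsilon.
\end{equation}

For (i), take $P'=P$ and argue by induction on $b$. If $\delta_b$ has weight $>\sigma$, there is nothing to prove in gap $b$. Otherwise let $\epsilon\ne0$ be its component of lowest weight $a\le\sigma$. By \eqref{eqn:commute}, $\epsilon$ commutes with $x_1,\dots,x_n$. Hence it is the multiplication by $\epsilon(1)$, which is therefore nonzero. The assumption on the first column gives $a=\sigma$. If $q=z^2$, then $\epsilon(1)$ is odd and anticommutes with $c$, and so it lies in $C_{\le B}\otimes\Lambda$.

For (ii), apply \eqref{eqn:commute} with $y=1$. By induction on $b$, it shows that $\delta_b$ and $\delta'_b$ agree in all weights $\le\sigma$.
\end{proof}

\subsection{Merging layers}

To pass from one weight system to another we need to compare their presentations.

\begin{lem}\label{lem:merge}
Let $\omega$ and $\omega'$ be weight systems, and let $P$ be a presentation for $\omega'$ all of whose modules $M'_j$ are quotients of $S$ by monomial ideals. Assume that, for $b\le B$, the modules $M_b$ defined by $\omega$ occur among the $M'_j$. Identify all layers with spans of monomials.

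Then the quotient of $P$ corresponding to $M_B$ is a presentation of height $B$ for $\omega$. It can be normalized for $\omega$ by a conjugation which preserves the filtration defined by $\omega'$.
\end{lem}

\begin{proof}
The layer $C_b$ is a sum of consecutive layers for $\omega'$. The twisted complex induced by $\delta$ on $C_b$ is the fibre of $P_b\to P_{<b}$, and so it is isomorphic to $C_b\otimes K$ in $\cat{T}$. The complex of morphisms from $K$ to it is $C_b\otimes\Lambda\otimes Q$. Counting dimensions, we see that its differential vanishes. Applying this differential to $C_b\otimes1$, we find that $\delta$ has no component from $C_b$ to itself. This is the first claim.

For the second one, let $M'_j$ lie between $M_{<b}$ and $M_b$. Write $C_b=L\oplus L'$, where $L'$ is the kernel of $C_b\to M'_j$. The component $L'\otimes K\to L\otimes K$ of $\psi_b$ is killed by the inclusion of $L\otimes K$ in the quotient of $P$ corresponding to $M'_j$. By (TR3), this inclusion is isomorphic to $L\otimes K\to M'_j$. So Lemma \ref{lem:scalar} shows that the scalar part of $\psi_b$ preserves $L'$.
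\end{proof}

\section{Moving the weights}\label{sec:weights}

We join equal weights to the weights of $f_0$ by the segment
\[
\omega_t:=(1-t)\,(1,\dots,1;5/4)+t\,(w_1,\dots,w_n;d/2),\qquad0\le t\le1.
\]
Each $\omega_t$ is a weight system. Since $f\in\mm^3$, for $t<1$ all the monomials of $f$ have weight $>2\sigma$. Let $\Sigma$ be the finite set of monomials which have weight $\le2\sigma$ for some $t$, and fix an integer $N>|\Sigma|$. Then $C_{\le2\sigma}$ always has fewer than $N$ layers, and $N\min_ie_i>2\sigma$.

\subsection{Adapted models}

In this subsection $\omega=\omega_t$ is fixed. Set
\[
\overline W:=\sum_{k\ge3}\bar m_k(\tau,\dots,\tau)\in\CC[x]\otimes\Lambda.
\]
This element has weight $2\sigma$, and so only the terms with $k<N$ contribute to it.

\begin{definition}
A model is \emph{adapted} to $\omega$ if it is admissible up to $N$ and has a normalized presentation of height $2\sigma$ such that $\delta-\tau$ has weight $>\sigma$. It is \emph{strictly adapted} if moreover it is strictly admissible up to $N$.
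\end{definition}

For an adapted model, apply the Maurer--Cartan equation of $\delta$ to $1\in C_0$ and take the part of weight $2\sigma$. We find that $\overline W$ vanishes in $C_{\le2\sigma}\otimes\Lambda$. In other words,
\begin{equation}\label{eqn:potential}
\overline W=0\quad\text{if }t<1,\qquad\qquad\overline W\in\CC f_0\quad\text{if }t=1.
\end{equation}

Let $\delta$ have weight $\ge\sigma$, and let $X_i\in\End(C_{\le B})$ be the coefficient of $\theta_i$ in its component of weight $\sigma$. We say that $\delta$ is \emph{cyclic} if $C_{\le B}$ is generated by $C_0$ under $X_1,\dots,X_n$. This property is not affected by normalizing the presentation.

\begin{lem}\label{lem:adapt}
Suppose that a model is admissible up to $N$ and has a presentation of height $\sigma$ with $\delta$ of weight $\ge\sigma$ and cyclic. Then there is a model adapted to $\omega$.
\end{lem}

\begin{proof}
Normalize the presentation and extend it to height $2\sigma$. The new entries of the first column have gap $>\sigma$. By Proposition \ref{prop:leading}, $\delta$ has weight $\ge\sigma$, and its component of weight $\sigma$ is the multiplication by an odd element $p\in\CC[x]\otimes\Lambda$ without constant term.

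By cyclicity, the coefficients of $\theta_1,\dots,\theta_n$ in $p$ generate the algebra $C_{\le\sigma}$. As $e_i<\sigma$ for all $i$, their linear parts are independent. So sending $\theta_i$ to the coefficient of $x_i$ in $p$ defines an automorphism $\Psi_1$ of $\Lambda$. For $r\ge2$ choose a cochain $\Psi_r$ of weight $\sigma$ such that $\Psi_r(\tau,\dots,\tau)$ is the part of $p$ of degree $r$ in $x$. The change of model $\Psi$ is homogeneous and carries $\tau$ to $p$. Transporting the presentation along its inverse gives the claim.
\end{proof}

\begin{lem}\label{lem:strict}
An adapted model with $\overline W=0$ can be changed into a strictly adapted one. If it is admissible up to $\infty$, the new model can be chosen strictly admissible up to $\infty$.
\end{lem}

\begin{proof}
Let $k\ge3$ be minimal with $\bar m_k\ne0$, within the range of admissibility. Then $\bar m_k$ is a cocycle, and its image under \eqref{eqn:hkr} is the part of degree $k$ of $\overline W$. So it is the coboundary of a cochain $\phi$ of weight $\sigma$. By \eqref{eqn:hkr} again, we can add a cocycle to $\phi$ and get $\phi(\tau,\dots,\tau)=0$. The change of model by $\pm\phi$ kills $\bar m_k$. It is homogeneous and fixes $\tau$. So the new model is again adapted and has $\overline W=0$. We conclude by induction on $k$, as each arity is affected only finitely many times.
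\end{proof}

\subsection{Crossing the walls}

We can now reach the end of the segment.

\begin{prop}\label{prop:path}
There is a model adapted to $\omega_1$.
\end{prop}

\begin{proof}
Consider the following affine functions of $t$:
\begin{itemize}
\item[(a)] $\wt(\mu)-\wt(\mu')$ and $\wt(\mu)-2\sigma$, for $\mu,\mu'\in\Sigma$;
\item[(b)] $\wt(\mu)-\wt(\mu')+\wt(a)-\sigma$, for $\mu,\mu'\in\Sigma$ and $a$ a monomial of $\Lambda$;
\item[(c)] $\wt(\phi)-2\sigma$, for $\phi$ in the monomial basis of the cochains of arity $\le N$.
\end{itemize}
They are finitely many. So there is a subdivision $0=t_0<\dots<t_r=1$ such that each of them has constant sign, possibly zero, on every open interval $(t_j,t_{j+1})$. We show by induction on $j$ that there is a model adapted to $\omega_{t_j}$.

For $t=0$ we have $3\min_ie_i>2\sigma$. So Lemma \ref{lem:high} gives a model which is admissible up to $N$. A normalized presentation of height $\sigma$ is given by the connecting morphism of \eqref{eqn:first}. Its components generate the radical of $\Lambda\otimes Q$, and hence $\delta$ has weight $\ge\sigma$ and is cyclic. Lemma \ref{lem:adapt} applies.

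Let now $j<r$, and put $\omega^-:=\omega_{t_j}$ and $\omega^+:=\omega_{t_{j+1}}$. By \eqref{eqn:potential} and Lemma \ref{lem:strict}, we have a model strictly adapted to $\omega^-$. By (c), it is admissible up to $N$ for $\omega^+$.

Let $\Sigma^-$ be the set of monomials of weight $\le2\sigma$ for $\omega^-$, and let $\Sigma^+$ be the set of monomials of weight $\le\sigma$ for $\omega^+$. By (a) we have $\Sigma^+\subseteq\Sigma^-$. Take $\omega':=\omega_t$, with $t>t_j$ very close to $t_j$. Then $\Sigma^-$ is an initial segment for the ordering of all monomials by $\omega'$-weight. By (a), on $\Sigma^-$ this ordering refines the orderings defined by $\omega^-$ and by $\omega^+$.

Choose a presentation $(P,\delta)$ for $\omega'$ on the span of $\Sigma^-$. By Lemma \ref{lem:merge}, we may assume that it is also a normalized presentation of height $2\sigma$ for $\omega^-$. By Proposition \ref{prop:leading}(ii),
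\begin{equation}\label{eqn:error}
\delta-\tau\ \text{ has weight}>\sigma\text{ for }\omega^-.
\end{equation}
By Lemma \ref{lem:merge} again, the quotient of $P$ spanned by $\Sigma^+$ is a presentation of height $\sigma$ for $\omega^+$. By \eqref{eqn:error} and (b), its differential has weight $\ge\sigma$ for $\omega^+$.

Finally, \eqref{eqn:error} shows that its operators $X_i$ differ from $x_i$ by terms which raise the $\omega^-$-weight more than $x_i$ does. So a product of the $X_i$ sends $1$ to the corresponding monomial plus monomials of higher $\omega^-$-weight. Hence the differential is cyclic, and Lemma \ref{lem:adapt} gives a model adapted to $\omega^+$.
\end{proof}

From now on the weight system is $\omega_1$. All weights lie in $\frac12\ZZ$, and $C=\CC[x]/(f_0)$.

\begin{prop}\label{prop:final}
There is a model which is admissible up to $\infty$ and satisfies $\overline W=\lambda f_0$, with $\lambda\ne0$.
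\end{prop}

\begin{proof}
Start from an adapted model and apply Lemma \ref{lem:high} for all $k>N$. These changes affect neither $\overline W$ nor presentations with fewer than $N$ layers. We get an adapted model which is admissible up to $\infty$, and $\overline W=\lambda f_0$ by \eqref{eqn:potential}.

Suppose that $\lambda=0$. By Lemma \ref{lem:strict}, we may assume that the model is strictly admissible up to $\infty$. Extend the presentation to all heights. By Proposition \ref{prop:leading}, $\delta-\tau$ has weight $>\sigma$. The inverse limit of the complexes of morphisms from $K$ to $P_b$ is $\prod_bC_b\otimes\Lambda\otimes Q$. Its differential is the multiplication by $\pm\tau$, plus terms which raise the weight by more than $\sigma$.

The complex $(C\otimes\Lambda,\tau)$ computes $\Ext^*_{\CC[x]}(\CC,C)$. This space is spanned by the classes of
\[
\Theta:=\theta_1\cdots\theta_n\qquad\text{and}\qquad\sum_iw_i\frac{\partial f_0}{\partial x_i}\frac{\partial\Theta}{\partial\theta_i},
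\]
of weights $\wt(\Theta)$ and $\wt(\Theta)+\sigma$. There is no cohomology in higher weight. By successive approximation, $\Theta$ can thus be completed to a cocycle by terms of higher weight. So the projection $\Hom^*_{\cat{T}}(K,M_b)\to\Hom^*_{\cat{T}}(K,K)$ is nonzero for every $b$.

Now compute this projection for $b=d$ by means of \eqref{eqn:koszul}. A cocycle in $M_d\otimes\Lambda$ lifts to $h\in S\otimes\Lambda$ such that the coefficients of $\partial h$ have weight $\ge d$. Then the coefficients of $fh=\partial^2h$ have weight $>d$. Hence $h\in\mm\otimes\Lambda$ and the projection is zero, a contradiction.
\end{proof}

\section{Enhancements and reconstruction}\label{sec:proofs}

Fix a model as in Proposition \ref{prop:final}. We produce a potential $W$ and realize $A$ inside $\MFdg(W)$. The two main theorems will follow.

\subsection{The potential}

Let $p\in S\otimes\Lambda$ be odd, with $p-\tau$ of weight $>\sigma$. It may have a constant term. Consider the sums
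\[
\kappa(p):=\sum_km_k(p,\dots,p),\qquad d_p(a):=\sum m_k(p,\dots,p,a,p,\dots,p).
\]
These sums, and the similar ones below, converge in $S\otimes\Lambda$. Indeed, each entry $\tau$ raises the degree in $x$, and by admissibility each entry $p-\tau$ raises the weight by at least $1/2$.

\begin{lem}\label{lem:weak}
There is such a $p$ with $\kappa(p)=W\cdot1$, where $W\in S$ has principal part $\lambda f_0$.
\end{lem}

\begin{proof}
The $\bar m_k$ form an $A_\infty$-structure. Inserting $\tau$ in all possible ways gives a curved $A_\infty$-structure on $\CC[x]\otimes\Lambda$ whose curvature $\lambda f_0$ is a multiple of the unit. So its unary operation $\bar d$ is a differential and satisfies the Leibniz rule for its binary operation $*$. Differentiating $\overline W=\lambda f_0$, we get $\bar d(\theta_i)=\lambda\,\partial f_0/\partial x_i$.

Modulo $(x_1,\dots,x_n)$ the product $*$ is the exterior one. Hence the elements $\theta_{i_1}*(\theta_{i_2}*\cdots)$, with $i_1<i_2<\cdots$, form a basis over $\CC[x]$. In this basis $\bar d$ is, up to signs, the Koszul differential of the regular sequence $\lambda\,\partial f_0/\partial x_i$. Therefore
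\begin{equation}\label{eqn:exact}
\ker\bar d=\operatorname{im}\bar d+\CC[x]\cdot1.
\end{equation}

Suppose that $\kappa(p)=W\cdot1+\rho$, where $W$ has principal part $\lambda f_0$ and $\rho$ has weight $\ge a$, for some $a>2\sigma$. This holds for $p=\tau$. The $A_\infty$-equations give $d_p(\kappa(p))=0$, and $d_p(1)=0$. So the component $\rho_a$ of weight $a$ satisfies $\bar d(\rho_a)=0$. By \eqref{eqn:exact}, $\rho_a=\bar d(v)+s\cdot1$, with $v$ odd of weight $a-\sigma>\sigma$ and $s$ of weight $a$. Then $\kappa(p-v)-(W+s)\cdot1$ has weight $>a$. We iterate and pass to the limit.
\end{proof}

We now apply the construction of \cite{CHL} to $p$. Set
\[
D(a):=\sum_km_k(a,p,\dots,p),\qquad a\in S\otimes\Lambda.
\]
The $A_\infty$-equations and $\kappa(p)=W\cdot1$ give $D^2=\pm W$, with a sign depending only on the conventions. We absorb it in $W$ and $\lambda$. So $L:=(S\otimes\Lambda,D)$ is a matrix factorization of $W$. The same equations say that
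\[
(a_1,\dots,a_r)\longmapsto\Big(a\mapsto\pm\sum_km_k(a_1,\dots,a_r,a,p,\dots,p)\Big)
\]
is an $A_\infty$-morphism $\Gamma$ from $A$ to the dg algebra $\End_S(L)$.

\begin{lem}\label{lem:qiso}
The morphism $\Gamma$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The complex $\End_S(L)=S\otimes\End(\Lambda)$ is complete for the filtration by weight. The operator $D$ raises weights by at least $\sigma$, and $\Gamma_1$ does not lower them. So it is enough to treat the leading parts $\bar D$ and $\bar\Gamma_1$. These are obtained by replacing $m_k$ with $\bar m_k$ and $p$ with $\tau$.

The operator $\bar D$ is the sum of the Koszul differential $D_1=m_2(-,\tau)$ and of terms of degree $\ge2$ in $x$. The constant term of $\bar\Gamma_1(a)$ is, up to sign, the left multiplication by $a$. Boundaries have no constant term, and so $\bar\Gamma_1$ is injective on cohomology.

The cohomology of $[D_1,-]$ is $\Ext^*_{\CC[x]}(\CC,\CC)$, which is spanned by these left multiplications. Take a cocycle for $\bar D$ which is homogeneous for the weight. Its part of lowest degree in $x$ is a cocycle for $D_1$. We can remove this part by subtracting a boundary or an element of the image of $\bar\Gamma_1$, of the same weight. The degree in $x$ is bounded in each weight, so the process ends. This proves surjectivity.
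\end{proof}

\subsection{The proofs of the main theorems}\label{subsec:end}

The first part of Theorem \ref{thm:main2} is now immediate.

\begin{proof}[Proof of Theorem \ref{thm:main2}{\rm(i)}]
By Lemma \ref{lem:qiso} and Section \ref{subsec:mf}, the object of $\MFdg(W+q)$ defined by $L$ has dg endomorphism algebra quasi-isomorphic to $A\otimes Q$. The singularity $W+q$ is isolated. By (F1) and (F3), $\MFdg(W+q)$ is quasi-equivalent to the dg category of perfect $A\otimes Q$-modules, and hence to $\cat{B}$. A substitution $x_i\mapsto\alpha^{w_i}x_i$ turns $W$ into a series $f'$ with principal part $f_0$.
\end{proof}

For the remaining statements we use the splitting lemma and the following results on an isolated singularity $g\in\CC[[y_1,\dots,y_r]]$. We write $J(g)$ for its Jacobian ideal and $T(g):=\CC[[y]]/((g)+J(g))$ for its Tjurina algebra.
\begin{itemize}
\item[(F4)] The zeroth Hochschild cohomology of $\MFdg(g)$, regarded as a $\ZZ$-graded dg category, is isomorphic to $T(g)$ \cite{HK}.
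\item[(F5)] If $g$ and $g'$ are in the same variables and $T(g)\iso T(g')$, then $g$ is a unit times $g'$ after a change of coordinates \cite{MY}.
\item[(F6)] $g$ is quasi-homogeneous in suitable coordinates if and only if $g\in J(g)$ \cite{Sa}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main2}{\rm(ii)}]
The dg category $\MFdg(g)$ is an enhancement of $\MF(f+q)$. By (i) and (F4), $T(g)\iso T(f')$ for some $f'$ with principal part $f_0$, and $\MF(g)\iso\MF(f'+q)$.

Write $g=g_1+q_1$, where $g_1$ has order at least $3$ and $q_1$ is a nondegenerate quadratic form in other variables. The number of variables of $g_1$ is the embedding dimension of $T(g_1)=T(g)$, and so it equals $n$. By (F5), we may assume that $g_1=uf'$ for a unit $u$. Then $g_1+q$ and $f'+q$ define isomorphic hypersurfaces, so that $\MF(g_1+q_1)\iso\MF(g_1+q)$. After rescaling the variables, $g_1$ has principal part $f_0$.

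It remains to see that the ranks of $q$ and $q_1$ have the same parity. Otherwise (F2) gives $\MF(g_1)\iso\MF(g_1+z^2)$. Comparing Serre functors, we see that every object of $\MF(g_1)$ is isomorphic to its shift. This fails for the residue field, whose odd endomorphisms are nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
One implication is (F2). For the other one, suppose first that both singularities have corank at most $1$. Then they are of type $A$, and the stable Auslander--Reiten quiver determines their type and the parity of their dimension \cite{Kn,Yo}.

By symmetry, we may now assume that $f$ has corank $n\ge2$. By the splitting lemma and (F6), we may write $f=f_0+q$, with $f_0\in\mm^3$ weighted homogeneous of degree $d$. As the singularity is isolated, for each $i$ some monomial $x_i^ax_j$ occurs in $f_0$, where $j$ may equal $i$. Here $a\ge2$, so $2w_i<d$ and $(\ast)$ holds.

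By Theorem \ref{thm:main2}(ii) and Arnold's normal form, $g$ is Kn\"orrer equivalent to $f'+q$, with $f'=f_0+\sum a_j\mu_j$. Since $g\in J(g)$, also $f'\in J(f')$. Hence
\[
\sum_iw_ix_i\frac{\partial f'}{\partial x_i}-d\cdot f'=\sum_j(\wt(\mu_j)-d)\,a_j\mu_j
\]
belongs to $J(f')$. A monomial basis of $\Jac(f_0)$ is also a basis of $\Jac(f')$ \cite[\S12]{AGV}. So all the $a_j$ vanish, and $g$ is Kn\"orrer equivalent to $f$.
\end{proof}

\end{document}
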